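\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}

\theoremstyle{definition}
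\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Elliptic curves with rank 24 and $j$-invariant 1728]{Infinitely many elliptic curves with rank 24 and $j$-invariant 1728 over every sufficiently large number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a number field $K_0$ such that every number field $K\supseteq K_0$ carries infinitely many elliptic curves of rank exactly $24$ and $j$-invariant $1728$, none of which comes from a proper subfield of $K$. More generally, the generic rank of any nonconstant elliptic curve over $\Qb(T)$ with $j$-invariant $1728$ is the rank of infinitely many of its fibres over a suitable number field. A 2-descent does not determine these ranks. We supplement it with elements of the Tate--Shafarevich group whose non-divisibility is detected by a ray class attached to the parameter.
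\end{abstract}

\maketitle

\section{Introduction}
By the Mordell--Weil theorem, an elliptic curve over a number field $K$ has finite rank. It is not known which integers are the rank of infinitely many elliptic curves over $K$. Specializing a curve over $K(T)$ gives infinitely many curves of rank \textit{at least} the generic rank, and the difficulty is to show that some of them have no further independent points.

Over every number field, rank $0$ occurs infinitely often by Mazur--Rubin \cite{MR}, and rank $1$ by Koymans--Pagano \cite{KP2} and Zywina \cite{Zy2}. Zywina obtained rank $2$ over $\Q$ \cite{Zy1}, and later each rank $r\le4$ over every number field \cite{Zy3}. For curves over $\Q(i)$ with $j$-invariant $1728$, Savoie obtained rank $2$ \cite{Sa1} and then ranks $4$ and $6$ \cite{Sa2}. The results in positive rank follow a strategy introduced in \cite{KP1}: additive combinatorics controls the bad primes of a fibre, and a 2-descent then gives an upper bound equal to the generic rank. Zywina remarks in \cite[\S1]{Zy3} that, for Elkies' family of generic rank $18$, it is unclear how to find any rank that occurs infinitely often.

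As in \cite{Sa1}, we say that $E/K$ is \textit{genuinely defined over} $K$ if it does not descend to any proper subfield of $K$. The heuristic of Park, Poonen, Voight and Wood \cite{PPVW} predicts that only finitely many elliptic curves over $\Q$ have rank above $21$. Over large number fields, Shioda's surfaces \cite{Sh2} give infinitely many genuinely defined curves beyond this bound, but specialization does not tell us their ranks. We determine such a rank. A statement is said to hold for every \textit{sufficiently large} number field if it holds for all number fields containing some fixed one.

\begin{thm}\label{thm-24}
For every sufficiently large number field $K$, there are infinitely many pairwise non-isomorphic elliptic curves
\[
y^2=x^3+(t^{24}-1)x,\qquad t\in K,
\]
that are genuinely defined over $K$ and have rank exactly $24$.
\end{thm}

Write $E_\alpha$ for the curve $y^2=x^3+\alpha x$. After a fractional linear change of $T$, every nonconstant elliptic curve over $\Qb(T)$ with $j$-invariant $1728$ takes the form
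\begin{equation}\label{eq-f}
\cE=E_{f(T)},\qquad f=\prod_{a=1}^n(T-e_a)^{m_a},\qquad m_a\in\{1,2,3\},\qquad 4\mid\deg f,
\end{equation}
where $n\ge2$ and the $e_a$ are distinct algebraic integers. Let $C$ be the smooth projective model of $w^4=f(T)$, which has two components if $f$ is a square, and let $J$ be its Jacobian. Theorem~\ref{thm-24} is a special case of a result about all of these families.

\begin{thm}\label{thm-general}
Let $\cE$ be as in \eqref{eq-f}, and let $r$ be the rank of $\cE(\Qb(T))$. Every number field is contained in a number field $K$ with the following property: there are infinitely many pairwise non-isomorphic curves $E=E_{f(t)}$, with $t\in K$, such that $E$ is genuinely defined over $K$,
\[
\rk E(K)=r,\qquad\text{and}\qquad \Sh(E/K)[2^\infty]\text{ is finite}.
\]
If $J$ has complex multiplication, then every sufficiently large number field has this property.
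\end{thm}

The general theorem of \cite{Zy3} applies to surfaces of geometric genus $0$, and its hypotheses keep $2$-torsion out of the Tate--Shafarevich groups of the chosen fibres. The surface in Theorem~\ref{thm-24} has geometric genus $5$. Its transcendental cohomology contributes to the Selmer groups of the fibres, and for our curves a descent via a 2-isogeny only gives $\rk E(K)\le44$. We close the gap by proving that $\Sh(E/K)[2^\infty]$, modulo its maximal divisible subgroup, needs $20$ generators.

The main step is a formula for the cup product of two cohomology classes specialized from the surface: it is their intersection number times the ray class of the numerator of $t-e_2$. If this ray class has Artin symbol $\gamma$, then the fibre behaves like a reduction of the surface with Frobenius $\gamma$, and the classes moved by $\gamma$ contribute to $\Sh$ rather than to the rank. Kai's theorem on linear patterns of primes \cite{Kai} lets us prescribe $\gamma$ while keeping the 2-isogeny Selmer group small. Our use of Kai's theorem follows \cite{KP1,Zy3}, and we choose auxiliary primes in the manner of \cite{MR}. The pairing argument is modelled on the Artin--Tate pairing for surfaces over finite fields \cite{Ta2}.

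We obtain no new rank over $\Q$ or $\Q(i)$, since our fields must trivialize the cohomology of the surface modulo a fixed power of $2$.

\section{$\Qb(T)$-points}
Fix $\cE$ as in \eqref{eq-f}. It extends to an elliptic scheme over $U=\PP^1\setminus\{e_1,\dots,e_n\}$. Put
\[
H=H^1_c(U_{\Qb},T_2\cE),\qquad V=H\otimes\Q,\qquad m=2n-4,\qquad d=m-r.
\]
Since $H^0_c$ of a locally constant sheaf on $U_{\Qb}$ vanishes, $H$ is a free $\Z_2$-module. The quotient $H/2^kH$ embeds in $H^1_c(U_{\Qb},\cE[2^k])$. The cup product and the Weil pairing give a pairing $\langle\ ,\ \rangle\colon H\times H\to\Z_2$. The absolute Galois group $G_F$ acts on $H$ whenever $F$ contains the $e_a$.

Let $\zeta\in\mu_4$ act on $C$ by $w\mapsto\zeta w$ and on $E_1$ by $(x,y)\mapsto(\zeta^2x,\zeta y)$.

\begin{lem}\label{lem-H}
The module $H$ has rank $m$, and $\langle\ ,\ \rangle$ is nondegenerate on $V$. Moreover,
\[
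V\cong\Hom_{\mu_4}(V_2J,V_2E_1)\qquad\text{and}\qquad \cE(\Qb(T))\otimes\Q\cong\Hom_{\mu_4}(J,E_1)\otimes\Q,
\]
and $\dim V^{G_F}=r$ for every sufficiently large number field $F$.
\end{lem}
\begin{proof}
The local monodromy at $e_a$ is a nontrivial element of $\mu_4$, which fixes no nonzero vector of $V_2\cE$. Hence $V=H^1(U_{\Qb},V_2\cE)$. The Euler characteristic formula gives the rank, and Poincar\'e duality gives the nondegeneracy.

The map $(x,y)\mapsto(x/w^2,y/w^3)$ identifies $\cE$ with $E_1$ over the inverse image $C^\circ\subset C$ of $U$. So $V=(H^1_c(C^\circ_{\Qb},\Q_2)\otimes V_2E_1)^{\mu_4}$. The points of $C\setminus C^\circ$ have nontrivial stabilizers and contribute no invariants. This gives the first isomorphism, compatibly with the Galois action.

The points of $\cE(\Qb(T))$ are the $\mu_4$-equivariant maps $C\to E_1$. If such a map induces zero on $J$, then it is locally constant, with values in $E_1[2]$. Conversely, consider the map $C\to J$ given by $Q\mapsto\sum_{Q'}([Q]-[Q'])$, where $Q'$ runs over the points above $e_1$ on the component of $Q$. It is equivariant and induces multiplication by a positive integer on $J$. This gives the second isomorphism. The last assertion follows from Faltings' theorem \cite{Fa}.
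\end{proof}

The following computation is an instance of Shioda's method for Delsarte surfaces \cite{Sh1}; see \cite{He} for a systematic study of their ranks.

\begin{lem}\label{lem-24}
If $f=T^{24}-1$, then $r=24$ and $J$ has complex multiplication.
\end{lem}
\begin{proof}
The curve $C$ is a quotient of a Fermat curve, so $J$ has complex multiplication. Let $N\subset H^1(C,\C)$ be the subspace on which $i\in\mu_4$ acts as multiplication by $i$. It is defined over $\Q(i)$ and has dimension $m/2=22$. It contains the holomorphic forms $T^{k-1}dT/w^3$ for $1\le k\le17$, and the complex conjugates of the holomorphic forms $T^{l-1}dT/w$ for $1\le l\le5$. Thus
\[
N=\bigoplus_{k\in\Z/24\Z,\ k\ne0,18}N_k,
\]
where $N_k$ is a line on which $T\mapsto\zeta_{24}T$ acts by $\zeta_{24}^k$. The line $N_k$ is holomorphic for $1\le k\le17$ and antiholomorphic for $19\le k\le23$.

The $i$-eigenline in $H^1(E_1,\C)$ is spanned by $dx/y$ and is defined over $\Q(i)$. So an equivariant morphism of rational Hodge structures $H^1(E_1,\Q)\to H^1(C,\Q)$ amounts to a holomorphic $\Q(i)$-rational vector in $N$. These vectors span the largest holomorphic subspace of $N$ that is stable under $\operatorname{Aut}(\C/\Q(i))$. This group permutes the $N_k$ by multiplying $k$ by $1,5,13,17$. The orbits that meet $\{19,\dots,23\}$ are
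\[
\{7,11,19,23\},\qquad\{4,20\},\qquad\{9,21\},\qquad\{14,22\}.
\]
Twelve lines remain. Hence $\Hom_{\mu_4}(J,E_1)\otimes\Q$ has dimension $12$ over $\Q(i)$, and $r=24$.
\end{proof}

\section{Computing the rank via descent}
We will compute ranks over fields of the following kind. Their existence is proved in Section~\ref{sec-last}.

\begin{defn}\label{def-adm}
A number field $K$ is \textit{admissible} if there are $\nu\ge1$, $\gamma\in G_K$ and $z_1,\dots,z_d\in V$ such that:
\begin{enumerate}
\item[(A1)] $K$ contains $\zeta_8$, the $e_a$, and the fourth roots of all $e_a-e_b$, and $\cE(K(T))$ has rank $r$;
\item[(A2)] $G_K$ acts trivially on $H/2^\nu H$, and $(g-1)z_s\in H$ for all $g\in G_K$ and all $s$;
\item[(A3)] the image of the map $H\to\Z_2^d$, $h\mapsto(\langle(\gamma-1)z_s,h\rangle)_s$, contains $2^{\nu-1}\Z_2^d$.
\end{enumerate}
\end{defn}

Throughout this section $K$ is admissible. In particular it is totally imaginary. For a finite set $S$ of finite places, $\OO_S$ denotes the ring of $S$-integers of $K$.

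\subsection{Bounding the rank with the $\pi$-Selmer group}
Let $E=E_\alpha$ with $\alpha\in K^\times$, and let $\pi$ be the endomorphism $1+i$ of $E$. Under the isomorphism $E_{-4\alpha}\cong E_\alpha$, it agrees up to units with the usual 2-isogeny and with its dual. The Kummer map $E(K)/\pi E(K)\to K^\times/K^{\times2}$ sends $(0,0)$ to $\alpha$ and any other point $(x,y)$ to $x$ \cite[X.4.9]{Si1}.

Let $L_v(\alpha)\subset K_v^\times/K_v^{\times2}$ be the image of the local Kummer map. The group $\Sel_\pi(E)$ consists of the square classes that lie in every $L_v(\alpha)$. By Tate local duality, $L_v(\alpha)$ is its own annihilator for the Hilbert symbol.

Suppose that $v\nmid2$ is finite, so that $L_v(\alpha)$ has order $2$. If $4\mid v(\alpha)$, then $E$ has good reduction and $L_v(\alpha)$ consists of the unit classes. If $\varpi$ is a uniformizer, then
\begin{equation}\label{eq-local}
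L_v(\alpha)=\langle\varpi\rangle\qquad\text{for }\alpha\in\varpi^kK_v^{\times4},\quad k\in\{1,2,3\}.
\end{equation}
Indeed, $\varpi$ is the image of $(0,0)$ if $k$ is odd. For $\alpha=\varpi^2$ it is the image of $(i\varpi,0)$, because $i$ is a square in $K$.

Let $\Sel_\infty(E)\subset H^1(K,E[2^\infty])$ be the $2^\infty$-Selmer group. Let $D(E)\cong(\Q_2/\Z_2)^{\rho(E)}$ be its maximal divisible subgroup, and put $X(E)=\Sel_\infty(E)/D(E)$. The finite group $X(E)$ is the quotient of $\Sh(E/K)[2^\infty]$ by its maximal divisible subgroup. We have $\rk E(K)\le\rho(E)$, with equality if and only if $\Sh(E/K)[2^\infty]$ is finite.

\begin{lem}\label{lem-bound}
We have $\rho(E)+\dim_{\F_2}X(E)[2]\le2\dim_{\F_2}\Sel_\pi(E)-2$.
\end{lem}
\begin{proof}
The map $\Sel_\pi(E)\to\Sel_\infty(E)[\pi]$ is surjective. Its kernel is $E(K)[2^\infty]/\pi E(K)[2^\infty]$, which has order $\#E(K)[\pi]=2$. Since $2=-i\pi^2$, it follows that
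\[
\dim\Sel_\infty(E)[2]\le2\dim\Sel_\infty(E)[\pi]=2\dim\Sel_\pi(E)-2.
\]
Finally, $\Sel_\infty(E)\cong D(E)\oplus X(E)$.
\end{proof}

\subsection{Computing the $\pi$-Selmer group}
We use Kai's theorem in the form recalled in \cite[\S2]{Zy3}.

\begin{thm}[{\cite[Proposition 13.2]{Kai}}]\label{thm-kai}
Let $S$ be a finite set of finite places of $K$ such that $\OO_S$ is a principal ideal domain in which $2\prod_{a\ne b}(e_a-e_b)$ is a unit. For $v\in S$, let $U_v\subset K_v^2$ be nonempty and open. Then there is a pair $(u,u')\in\OO_S^2$, lying in every $U_v$, such that the elements $u-e_au'$ generate $n$ distinct nonzero prime ideals of $\OO_S$.
\end{thm}

Let $S_0$ be a set of places as in Theorem~\ref{thm-kai}. For $t\in K$ with $f(t)\ne0$, define
\[
\fa_t=\prod_{\p\notin S_0}\p^{\max(0,\,v_\p(t-e_2))}.
\]

\begin{prop}\label{prop-selmer}
Let $M/K$ be a finite abelian extension unramified outside $S_0$, and let $\sigma\in\Gal(M/K)$. For $v\in S_0$, let $\Omega_v\subset K_v$ be an open neighbourhood of $e_1$. Then there are infinitely many pairwise non-isomorphic curves $E=E_{f(t)}$, with $t\in K$, such that:
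\begin{enumerate}
\item[(i)] $t\in\Omega_v$ for all $v\in S_0$;
\item[(ii)] the Artin symbol of $\fa_t$ in $\Gal(M/K)$ is $\sigma$;
\item[(iii)] $\dim_{\F_2}\Sel_\pi(E)\le n-1$;
\item[(iv)] $E$ is genuinely defined over $K$.
\end{enumerate}
\end{prop}
\begin{proof}
\textit{Step 1: auxiliary primes.} We consider finite sets $S\supseteq S_0$ together with elements $t_v\in K_v$ for $v\in S$. We require that $f(t_v)\ne0$, that $t_v\in\Omega_v$ for $v\in S_0$, and that $t_v-e_1$ is a uniformizer for $v\in S\setminus S_0$. Put $L_v=L_v(f(t_v))$. For $v\in S\setminus S_0$ and $b\ne1$, the element $t_v-e_b$ is a fourth power by (A1) and Hensel's lemma. So $L_v=\langle t_v-e_1\rangle$ at these places, by \eqref{eq-local}. Define
\[
\Sigma=\{\delta\in\OO_S^\times/\OO_S^{\times2}:\ \delta\in L_v\text{ for all }v\in S\}.
\]
Since $\OO_S$ is principal, $\OO_S^\times/\OO_S^{\times2}$ is the group of square classes with even valuation outside $S$.

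Choose a rational prime $p$ that splits completely in $K$ and lies under no place of $S_0$. Start with $S=S_0\cup\{\p_0\}$ for one place $\p_0\mid p$, and with any allowed $t_v$. No other place above $p$ will be added to $S$.

Suppose that $\Sigma$ contains some $\delta\ne1$. Add to $S$ a new place $\p$ at which $\delta$ is not a square, with any allowed $t_\p$. If $\delta'$ lies in the new group $\Sigma$, then $(\delta,\delta')_v=1$ for all $v\ne\p$, because each $L_v$ is isotropic. By Hilbert reciprocity, $(\delta,\delta')_\p=1$. So $\delta'$ has even valuation at $\p$, and since $\delta'\in L_\p$, it is a square at $\p$. Thus $\delta'$ lies in the old group $\Sigma$ and differs from $\delta$. After finitely many such steps we have $\Sigma=1$.

Now take one more place $\p\notin S$. The group $\OO_{S\cup\{\p\}}^\times$ modulo squares has dimension $\frac12[K:\Q]+\#S+1$. The subspace $\bigoplus_{v\in S}L_v$ of $\bigoplus_{v\in S}K_v^\times/K_v^{\times2}$ has codimension $\frac12[K:\Q]+\#S$. Hence some nontrivial class $\delta$ in the first group lies in $L_v$ for all $v\in S$. As $\Sigma=1$, it has odd valuation at $\p$. Add $\p$ to $S$, taking $t_\p-e_1$ in the square class of $\delta$. We now have
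\[
\Sigma=\langle\delta\rangle\qquad\text{and}\qquad\sqrt\delta\notin M,
\]
the latter because $M/K$ is unramified at $\p$.

\textit{Step 2: the choice of $t$.} Extend $\sigma$ to an element $\tau\in\Gal(M(\sqrt\delta)/K)$ with $\tau\sqrt\delta=-\sqrt\delta$. The extension $M(\sqrt\delta)/K$ is abelian and unramified outside $S$, and $\OO_S$ is principal. So there are $\lambda_v\in K_v^\times$ with $\prod_{v\in S}\rec_v(\lambda_v)=\tau^{-1}$, where $\rec_v$ is the local reciprocity map.

Let $R$ be a finite set of finite places that is disjoint from $S$ and contains all places above $p$ except $\p_0$. Apply Theorem~\ref{thm-kai} to $S\cup R$, taking $(u,u')$ very close to
\[
\frac{\lambda_v}{t_v-e_2}\,(t_v,1)\quad\text{for }v\in S,\qquad\qquad(1,0)\quad\text{for }v\in R.
\]
Then $u,u'\in\OO_S$, and the elements $q_a=u-e_au'$ generate distinct primes $\q_a\notin R$ of $\OO_S$. Put $t=u/u'$ and $E=E_{f(t)}$. Then (i) holds, and $L_v(f(t))=L_v$ for $v\in S$.

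No $\q_a$ divides $u'$, since it would then divide all the $q_b$. So $t-e_a$ is a uniformizer at $\q_a$, and $\fa_t=\q_2$. Since $q_2$ is close to $\lambda_v$ for $v\in S$, Artin reciprocity shows that $\q_2$ has Frobenius $\tau$. This proves (ii), and it shows that $\delta$ is not a square at $\q_2$.

Up to a fourth power, $f(t)$ equals $\prod_aq_a^{m_a}$. So $E$ has good reduction outside $S\cup\{\q_1,\dots,\q_n\}$, and it has bad reduction at $\p_0$ and at each $\q_a$. Repeating the construction with the $\q_a$ added to $R$ gives infinitely many isomorphism classes.

Suppose that $E$ descends to a subfield $F\subseteq K$. Since $p$ splits completely, $E$ then has bad reduction at each of the $[K:F]$ places above $\p_0\cap F$. But $\p_0$ is the only bad place above $p$. Hence $F=K$, which proves (iv).

\textit{Step 3: the Selmer group.} Consider the map
\[
\Sel_\pi(E)\longrightarrow\F_2^n,\qquad\xi\longmapsto(v_{\q_a}(\xi))_a.
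\]
Its kernel lies in $\Sigma=\langle\delta\rangle$. By \eqref{eq-local} we have $L_{\q_2}(f(t))=\langle t-e_2\rangle$, and this group does not contain the nonsquare unit $\delta$. So the map is injective. For $\xi\in\Sel_\pi(E)$, the symbol $(\xi,\delta)_v$ is trivial at every place other than the $\q_a$. Hilbert reciprocity therefore gives
\[
\prod_{a=1}^n\Big(\frac{\delta}{\q_a}\Big)^{v_{\q_a}(\xi)}=1.
\]
Since $\big(\frac{\delta}{\q_2}\big)=-1$, the image lies in a hyperplane. This proves (iii).
\end{proof}

\subsection{Constructing elements of the Tate--Shafarevich group}
Fix a basis $h_1,\dots,h_m$ of $H$. By (A2), the cocycle $g\mapsto(g-1)z_s$ becomes a homomorphism modulo $2^\nu H$. So there are continuous characters $\chi_{sl}\colon G_K\to\Z/2^\nu\Z$ with
\begin{equation}\label{eq-chi}
(g-1)z_s\equiv\sum_{l=1}^m\chi_{sl}(g)h_l\pmod{2^\nu H}.
\end{equation}
We evaluate these characters on ideals through the Artin map.

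\begin{prop}\label{prop-sha}
There are a set $S_0$ as in Theorem~\ref{thm-kai}, outside which the $\chi_{sl}$ are unramified, and open neighbourhoods $\Omega_v\subset K_v$ of $e_1$ for $v\in S_0$, with the following property. Let $t\in K$ lie in every $\Omega_v$ and satisfy $f(t)\ne0$, and put $E=E_{f(t)}$. Then there is a homomorphism $\Phi\colon H\to\Sel_\infty(E)$ such that
\[
\Phi(h)\in D(E)\quad\Longrightarrow\quad\sum_{l=1}^m\chi_{sl}(\fa_t)\langle h_l,h\rangle\equiv0\pmod{2^\nu}\quad\text{for all }s.
\]
\end{prop}
\begin{proof}
\textit{Step 1: two identities on $\PP^1_K$.} Let $\cF_k$ be the extension by zero of $\cE[2^k]$ from $U$ to $\PP^1$. Let $\cG$ be the extension by zero of $\mu_{2^\nu}$ from $\PP^1\setminus\{e_1\}$. The Weil pairing gives a map $\cF_\nu\otimes\cF_\nu\to\cG$.

We have $H^0(\PP^1_{\Qb},\cF_k)=0$. So the Hochschild--Serre spectral sequence gives an equality and a map
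\[
H^1(\PP^1_K,\cF_k)=H^1_c(U_{\Qb},\cE[2^k])^{G_K},\qquad
\varepsilon\colon H^1\big(K,H^1_c(U_{\Qb},\cE[2^k])\big)\to H^2(\PP^1_K,\cF_k),
\]
both functorial in the sheaf. By (A2), we may thus regard each $h_l$ as a class in $H^1(\PP^1_K,\cF_\nu)$. Up to sign, $\varepsilon$ sends the cocycle \eqref{eq-chi} to $\sum_l\chi_{sl}\cup h_l$.

Fix $k$ with $2^kz_s\in H$ for all $s$. The inclusion $\iota\colon\cF_\nu\to\cF_{\nu+k}$ induces multiplication by $2^k$ from $H/2^\nu H$ to $H/2^{\nu+k}H$. It therefore sends \eqref{eq-chi} to the coboundary of $2^kz_s$. Hence
\begin{equation}\label{eq-R1}
\iota\Big(\sum_l\chi_{sl}\cup h_l\Big)=0\qquad\text{in }H^2(\PP^1_K,\cF_{\nu+k}).
\end{equation}

The cohomology of $\cG$ on $\PP^1_{\Qb}$ is the compactly supported cohomology of an affine line. It is $\Z/2^\nu\Z$ in degree $2$ and zero in the other degrees. So $H^2(\PP^1_K,\cG)=\Z/2^\nu\Z$, generated by the cycle class $[e_2]$. Hence
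\begin{equation}\label{eq-R2}
h_l\cup h_{l'}=\langle h_l,h_{l'}\rangle\,[e_2]\qquad\text{in }H^2(\PP^1_K,\cG).
\end{equation}

\textit{Step 2: spreading out.} Take $S_0$ as in Theorem~\ref{thm-kai} and containing the places where some $\chi_{sl}$ ramifies. Put $B=\Spec\OO_{S_0}$ and $P=\PP^1_B$. The $e_a$ define disjoint sections of $P$, and $\cE$ is an elliptic scheme over their complement. So $\cF_\nu$, $\cF_{\nu+k}$ and $\cG$ are defined on $P$.

Let $Z\to\PP^1_K\setminus\{e_2\}$ be an affine \'etale neighbourhood of $e_1$, with a marked $K$-point above $e_1$. For a sheaf $\cF$ on $P$, let $H^*(P,Z;\cF)$ be the relative cohomology, defined by the mapping fibre of $R\Gamma(P,\cF)\to R\Gamma(Z,\cF)$. The limit of the schemes $Z$ is the henselization of $\PP^1_K$ at $e_1$. Our three sheaves vanish at its closed point, so they have no cohomology on it. For each of them it follows that
\[
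\varinjlim_{S_0,\,Z}H^*(P,Z;\cF)=H^*(\PP^1_K,\cF).
\]
We can therefore fix $S_0$, $Z$ and lifts of the $h_l$ to $H^1(P,Z;\cF_\nu)$ such that the finitely many identities \eqref{eq-R1} and \eqref{eq-R2} hold in the relative groups. Here $[e_2]$ is the image of the cycle class with support in the section $e_2$. This makes sense because the image of $Z$ avoids that section.

Since $Z\to\PP^1_K$ is \'etale, the image of $Z(K_v)$ contains an open neighbourhood $\Omega_v\subset K_v$ of $e_1$ for each $v\in S_0$.

\textit{Step 3: specialization.} Let $t$ be as in the statement, and view it as a section $B\to P$. Let $B_t\subset B$ be the open set on which it avoids all the $e_a$. Then $E$ is an elliptic scheme over $B_t$, and $t^*\cF_\nu$ is the extension by zero of $E[2^\nu]$. Lifting $t$ to $Z(K_v)$ for each $v\in S_0$ gives a morphism of pairs
\[
\Big(B,\coprod_{v\in S_0}\Spec K_v\Big)\longrightarrow(P,Z).
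\]
The relative cohomology of the first pair is the compactly supported cohomology $H_c^*(B,-)$ of \cite[II.2]{Mi}; the complex places contribute nothing. We recall that there are injections
\[
\inv\colon H^3_c(B_t,\mu_{2^\nu})=H^3_c(B,\mu_{2^\nu})\longrightarrow\Q/\Z,
\]
compatible as $\nu$ increases. For $\chi\in H^1(B,\Z/2^\nu\Z)$ and a closed point $\p$ of $B$, local class field theory gives $\inv(\chi\cup[\p])=\pm\chi(\p)/2^\nu$, with a sign that depends only on conventions.

Pulling back the $h_l$ defines a homomorphism $c\colon H\to H^1_c(B_t,E[2^\nu])$. Let $x(h)$ be the image of $c(h)$ in $H^1(B_t,E[2^\nu])$. This class is unramified on $B_t$ and locally trivial at all other places. So its image $\Phi(h)$ in $H^1(K,E[2^\infty])$ lies in $\Sel_\infty(E)$. Put
\[
\eta_s=\sum_l\chi_{sl}\cup c(h_l)\in H^2_c(B_t,E[2^\nu]).
\]
The divisor $e_2$ pulls back to the divisor $\fa_t$ on $B$. Thus \eqref{eq-R2} gives
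\[
c(h_l)\cup x(h)=\langle h_l,h\rangle\,[\fa_t]\qquad\text{in }H^2_c(B,\mu_{2^\nu}).
\]
Combining this with \eqref{eq-R1}, we obtain
\begin{equation}\label{eq-spec}
\iota(\eta_s)=0\qquad\text{and}\qquad\inv(\eta_s\cup x(h))=\pm\frac1{2^\nu}\sum_l\chi_{sl}(\fa_t)\langle h_l,h\rangle.
\end{equation}

\textit{Step 4: divisible classes.} Suppose that $\Phi(h)\in D(E)$. Write $\Phi(h)=2^k\xi$ with $\xi\in D(E)$. The class $\xi$ is unramified on $B_t$ and killed by $2^{\nu+k}$. So it is the image of some $x'\in H^1(B_t,E[2^{\nu+k}])$.

Let $\theta\colon E[2^{\nu+k}]\to E[2^\nu]$ be multiplication by $2^k$. Then $x(h)-\theta(x')$ vanishes in $H^1(B_t,E[2^\infty])$, so it is the Kummer class of a torsion point of $E(K)$. After adding to $x'$ the Kummer class of the same point at level $2^{\nu+k}$, we have $\theta(x')=x(h)$. By the compatibility of the Weil pairings,
\[
\inv(\eta_s\cup x(h))=\inv(\eta_s\cup\theta(x'))=\inv(\iota(\eta_s)\cup x')=0.
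\]
The result now follows from \eqref{eq-spec}.
\end{proof}

\begin{thm}\label{thm-adm}
Every admissible number field $K$ has the property stated in Theorem~\ref{thm-general}.
\end{thm}
\begin{proof}
Take $S_0$ and the $\Omega_v$ from Proposition~\ref{prop-sha}. Apply Proposition~\ref{prop-selmer} with $M$ the field cut out by all the $\chi_{sl}$ and with $\sigma=\gamma|_M$. Let $E=E_{f(t)}$ be one of the resulting curves. By (ii) and \eqref{eq-chi},
\[
\sum_l\chi_{sl}(\fa_t)\langle h_l,h\rangle\equiv\langle(\gamma-1)z_s,h\rangle\pmod{2^\nu}.
\]
So the kernel of the map $H\to X(E)$ induced by $\Phi$ is contained in the kernel of
\[
H\longrightarrow(\Z/2^\nu\Z)^d,\qquad h\longmapsto(\langle(\gamma-1)z_s,h\rangle)_s.
\]
By (A3), the image of the latter map contains $(\Z/2\Z)^d$. Thus $(\Z/2\Z)^d$ is a subquotient of the finite abelian group $X(E)$, and $\dim X(E)[2]\ge d$. Lemma~\ref{lem-bound} and (iii) now give
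\[
\rho(E)\le2(n-1)-2-d=m-d=r.
\]
On the other hand, $\cE$ is nonconstant and $\cE(K(T))$ has rank $r$. By Silverman's specialization theorem \cite{Si2}, we have $\rk E_{f(t)}(K)\ge r$ for all but finitely many $t\in K$. After discarding these $t$, we get $\rk E(K)=\rho(E)=r$. In particular, $\Sh(E/K)[2^\infty]$ is finite.
\end{proof}

For these curves all the inequalities in the proof are equalities. So $\dim\Sel_\pi(E)=n-1$ and $\dim\Sh(E/K)[2]=d$. For $f=T^{24}-1$ these dimensions are $23$ and $20$.

\section{Infinitely many rank 24 curves over large number fields}\label{sec-last}
It remains to construct admissible fields. To find an element $\gamma$ that fixes only the algebraic part of $V$, we use the following theorem of Khare and Larsen. It is not needed for Theorem~\ref{thm-24}.

\begin{thm}[\cite{KL}]\label{thm-KL}
Let $A$ and $A'$ be abelian varieties over a number field $F$. Suppose that there is a nonzero homomorphism between the reductions of $A$ and $A'$ for a set of primes of $F$ of density one. Then there is a nonzero homomorphism $A\to A'$ over $\Qb$.
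\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-general}]
By Theorem~\ref{thm-adm}, it suffices to find admissible fields. Enlarge the given number field to a number field $F$ that satisfies (A1) and the following conditions:
\begin{itemize}
\item $G_F$ acts trivially on $H/4H$;
\item $\dim V^{G_{F'}}=r$ for every finite extension $F'/F$;
\item $J$ is isogenous over $F$ to $E_1^k\times A$ for some $k\ge0$, where $\Hom_{\Qb}(A,E_1)=0$.
\end{itemize}
Every eigenvalue $\lambda$ of an element of $G_F$ on $V$ then satisfies $\lambda\equiv1\pmod4$. For the $2$-adic absolute value and all $N\ge1$, this gives
\begin{equation}\label{eq-power}
|\lambda^N-1|=|N|\,|\lambda-1|.
\end{equation}
If $y_1,\dots,y_d\in H$ are linearly independent, then by Lemma~\ref{lem-H} there is an integer $\nu\ge1$ such that
\begin{equation}\label{eq-nu}
\{(\langle y_s,h\rangle)_s:\ h\in H\}\supseteq2^{\nu-1}\Z_2^d.
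\end{equation}

\textit{The general case.} By Theorem~\ref{thm-KL}, there is a prime $\p\nmid2$ of $F$ of degree one at which $J$ has good reduction and the reductions satisfy $\Hom(A_\p,E_{1,\p})=0$. Since $i\in F$, the curve $E_{1,\p}$ is ordinary. Hence $\Hom(J_\p,E_{1,\p})\otimes\Q=\Hom(J,E_1)\otimes\Q$.

Let $\gamma_0\in G_F$ be a Frobenius element at $\p$. By Tate's theorem \cite{Ta1} and Lemma~\ref{lem-H}, it acts semisimply on $V$, with a fixed space of dimension $r$. So $V_1=(\gamma_0-1)V$ has dimension $d$. By \eqref{eq-power}, the operator $\gamma_0^N-1$ is invertible on $V_1$ for all $N\ge1$.

Choose a basis $y_1,\dots,y_d\in H$ of $V_1$, and choose $\nu$ as in \eqref{eq-nu}. Let $G'\subset G_F$ be the kernel of the action on $H/2^\nu H$, and let $\gamma$ be a positive power of $\gamma_0$ that lies in $G'$. Put $z_s=(\gamma-1)^{-1}y_s\in V_1$. The elements of $G'$ that fix the images of all the $z_s$ in the discrete module $V/H$ form an open subgroup containing $\gamma$. Its fixed field is admissible and contains $F$.

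\textit{The case of complex multiplication.} After enlarging $F$, we may assume that $G_F$ acts diagonally on $V\otimes\Qb_2$. The space $V_1=\sum_{g\in G_F}(g-1)V$ then has dimension $d$. Fix an eigenbasis of $V_1\otimes\Qb_2$, with characters $\psi_1,\dots,\psi_d$. By \eqref{eq-power}, each $\psi_s$ is nontrivial on every open subgroup of $G_F$.

Fix $b\ge1$ with $2^b>d$. Let $\mathcal B$ be the set of endomorphisms of $V_1$ that are diagonal in the chosen eigenbasis, with entries of absolute value at most $2^b$. This set is bounded and contains the identity. So there is a basis $y_1,\dots,y_d$ of $V_1$ with $\mathcal By_s\subset H$ for all $s$. Choose $\nu$ as in \eqref{eq-nu}, and let $K_0/F$ be the extension cut out by $H/2^\nu H$. We claim that every number field $K\supseteq K_0$ is admissible.

For each $s$, put
\[
\beta_s=\max_{g\in G_K}|\psi_s(g)-1|>0,\qquad G_s=\{g\in G_K:\ |\psi_s(g)-1|\le2^{-b}\beta_s\}.
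\]
Then $G_s$ is an open normal subgroup of $G_K$. By \eqref{eq-power}, an element that attains the maximum has order $2^b$ in $G_K/G_s$. So each of the $d$ subgroups $G_s$ has index greater than $d$, and some $\gamma\in G_K$ lies in none of them.

For this $\gamma$, the operator $\gamma-1$ is invertible on $V_1$, and $(g-1)(\gamma-1)^{-1}\in\mathcal B$ for all $g\in G_K$. The vectors $z_s=(\gamma-1)^{-1}y_s$ therefore satisfy (A2), and (A3) is \eqref{eq-nu}. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-24}]
The polynomial $f=T^{24}-1$ has the form \eqref{eq-f}. By Lemma~\ref{lem-24}, we have $r=24$, and $J$ has complex multiplication. Now apply Theorem~\ref{thm-general}.
\end{proof}

\end{document}
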